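\documentclass[oneside,a4paper,12pt]{article}

\usepackage{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\Aff}{\operatorname{Aff}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{Irreducible normal crossing surfaces with prescribed fundamental group}}
\author{Claude}
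\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We answer a question of Simpson: every finitely presented group is the fundamental group of an irreducible complex projective surface whose only singularities are normal crossings. We also disprove, for every $n\geq4$, Kapovich's conjecture that generic Dirichlet tilings of hyperbolic $n$-space are simple.
\end{abstract}

\section{Introduction}\label{section:introduction}
A complex variety of dimension $n$ has \emph{normal crossings} if it is locally analytically isomorphic to the hypersurface $z_1\cdots z_{n+1}=0$ in $\C^{n+1}$. Different local branches may belong to the same irreducible component. Simpson \cite{Simpson} proved that every finitely presented group is the fundamental group of an irreducible projective variety, and asked whether the variety can be chosen with normal crossings; see \cite[Question 1.1]{Kapovich}. We show that it can.

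\begin{theorem}\label{main}
Every finitely presented group is the fundamental group of an irreducible complex projective surface $W$ with normal crossings. One can choose $W$ so that it is defined over $\Q$, its canonical bundle is ample, and its normalization is the blow-up of $\PP^2$ at finitely many points.
\end{theorem}

The components, double curves and triple points of a normal crossing surface are the vertices, edges and triangles of its dual complex. For an irreducible surface this complex has one vertex, and we may not simplify it by adding others. Ge \cite{Ge} recently overcame the same restriction in his proof that cusped hyperbolic $3$-manifolds have geometric ideal triangulations. He assigns independent heights to the vertices of the unglued cells, writes compatibility as a linear system modulo affine functions, counts the equations by Euler's formula, and refines without new vertices.

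Our construction resembles this method, with lines in a plane in place of the faces of polyhedra. Each end of an edge of a one-vertex complex receives a line of fixed slope and variable height. The two lines of an edge must then be paired by a projective map which matches certain intersection points. The terms in the following statement are defined in Sections \ref{section:preliminaries} and \ref{section:compatible}.

\begin{theorem}[Compatible line arrangements]\label{main-2}
Let $\cP$ be a triangular presentation in which every generator occurs at least three times. Then $\cP$ can be refined, without changing the homotopy type of its complex, to an admissible presentation which carries a generic compatible height function.
\end{theorem}

The construction also controls the homotopy type of the dual complex.

\begin{theorem}\label{main:homotopy}
Every finite connected $2$-complex is homotopy equivalent to the dual complex of an irreducible projective normal crossing surface with smooth rational normalization.
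\end{theorem}

Kapovich \cite{Kapovich} approached Simpson's question through Dirichlet tilings of hyperbolic space. Such a tiling is \emph{simple} if every face of codimension $k$ lies in exactly $k+1$ tiles, and this is the condition that produces normal crossings. He conjectured that it holds for a generic base point in every dimension, for a class of discrete groups containing all torsion-free ones \cite[Section 3]{Kapovich}. Our last result, which is independent of the others, disproves this conjecture.

\begin{theorem}\label{main:dirichlet}
For every $n\geq4$ there are a closed orientable hyperbolic manifold $\HH^n/\Gamma$ and a nonempty open set $U\subset\HH^n$ such that the Dirichlet tiling of $\Gamma$ based at $x$ is not simple for any $x\in U$.
\end{theorem}

\subsection*{Background and previous work}
Fundamental groups of smooth projective varieties are subject to many restrictions \cite{ABCKT}. Simpson's theorem, which goes back to a problem of Toledo, shows that these disappear for irreducible varieties with arbitrary singularities. Kapovich-Koll\'ar \cite{KK} realized every finitely presented group by a reducible projective surface with simple normal crossings, and Koll\'ar \cite{KollarDual} realized every finite simplicial complex as the dual complex of a simple normal crossing variety.

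The closest earlier result known to us is due to Kapovich \cite{Kapovich}. Using a universality theorem of Panov-Petrunin \cite{PanovPetrunin}, he realized every finitely presented group by an irreducible projective surface with normal crossings and Whitney umbrellas. He could avoid the umbrellas for fundamental groups of compact hyperbolic $3$-manifolds with possibly empty convex boundary. Theorem \ref{main} avoids them for all finitely presented groups.

Gluing a rational surface to itself along curves is an old technique. An irreducible normal crossing surface of this kind appears in Mumford's construction of a fake projective plane \cite{Mumford}. Franciosi-Pardini-Rollenske \cite{FPR} computed fundamental groups of stable surfaces obtained by gluing lines in a plane. From \cite{KK} we take the ideas of blowing up unwanted intersections and of comparing the fundamental group of a variety with that of a polyhedral complex. The paper \cite{Ge} has the similar method described above, but none of its theorems is used. One difference is that Ge needs only a nonzero solution of his linear system at each step. We need a solution in general position, and so we refine before we solve.

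The genericity problem for Dirichlet tilings originates with J\o rgensen-Marden \cite{JM}. D\'iaz-Ushijima \cite{DU} found a gap in their argument and treated torsion-free Fuchsian groups. In dimension three, Kapovich \cite{Kapovich} proved generic simplicity away from the vertices, and he reports a preprint of Ushijima which proves it everywhere for purely loxodromic subgroups of $\mathrm{PSL}_2(\C)$.

\subsection*{Organization of the paper}
Section \ref{section:preliminaries} fixes notation for triangular presentations and describes the gluing construction. Section \ref{section:compatible} proves Theorem \ref{main-2}, and Section \ref{section:proof-main} deduces Theorem \ref{main}. Section \ref{section:further} proves Theorems \ref{main:homotopy} and \ref{main:dirichlet}. Section \ref{section:consequences} records some consequences.

\section{Triangular presentations and glued surfaces}\label{section:preliminaries}

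This section reduces the construction of $W$ to finding a suitable configuration of curves on a smooth surface. Fundamental groups refer to the classical topology.

\subsection{Triangular presentations}
A \emph{triangular presentation} $\cP$ consists of $m\geq1$ generators and a list of $r$ relators, each a word of length three in the generators and their inverses. The words need not be reduced or distinct. The presentation complex $|\cP|$ has one vertex, $m$ oriented edges and $r$ triangles. Its Euler characteristic is
\[
\chi(\cP)=1-m+r.
\]
A \emph{side} is a side of one of the $r$ triangles before gluing. Every side is labelled by a generator and is oriented by its label. We write $n_a$ for the number of sides labelled $a$, so that $\sum_an_a=3r$.

A generator $a$ has an initial end $a^+$ and a terminal end $a^-$. Let $V$ be the set of all $2m$ ends. The \emph{link} $\Lambda(\cP)$ is the link of the vertex of $|\cP|$. It is a graph with vertex set $V$ and with one edge for each corner of each triangle. For example, the triangle of a relation $c=ab$ has the corners
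\begin{equation}\label{equation:corners}
\{c^+,a^+\},\qquad\{a^-,b^+\},\qquad\{b^-,c^-\}.
\end{equation}
A side $\alpha$ labelled $a$ has an initial corner $\alpha^+$, which contains $a^+$, and a terminal corner $\alpha^-$, which contains $a^-$. The link is \emph{simple} if it has no loops or multiple edges. In that case, for each sign, $\alpha\mapsto\alpha^\pm$ is a bijection from the sides labelled $a$ to the edges of $\Lambda(\cP)$ at $a^\pm$.

\begin{lemma}\label{lemma:presentations}
Every finite connected $2$-complex is homotopy equivalent to $|\cP|$ for some triangular presentation $\cP$. Every finitely presented group has a triangular presentation with $n_a\geq3$ for all $a$.
\end{lemma}

\begin{proof}
Collapse a maximal tree and homotope the attaching maps to obtain a presentation complex. Add a generator $e$ with the relator $e$, and append copies of $ee^{-1}$ until every relator has length at least three. Cut each relator polygon into triangles by diagonals, which become new generators. None of these steps changes the homotopy type.

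For the second statement, start from any triangular presentation of the group. For each generator $a$, add a generator $a'$ and the relation $a'=aa$. Then list every relator three times.
\end{proof}

\subsection{Pinching}
We use the following case of Ferrand's theorem \cite[Th\'eor\`eme 5.4]{Ferrand}. Let $X$ and $\Sigma$ be reduced projective schemes over a field, let $D\subset X$ be a reduced closed subscheme, and let $g:D\to\Sigma$ be finite and surjective. Then the pushout $W=X\sqcup_D\Sigma$ of ringed spaces is a scheme. The map $\nu:X\to W$ is finite, $\Sigma\to W$ is a closed immersion, and $\nu$ maps $X\setminus D$ isomorphically onto $W\setminus\Sigma$. By construction there is an exact sequence
\begin{equation}\label{equation:pinching}
0\longrightarrow\cO_W\longrightarrow\nu_*\cO_X\oplus\cO_\Sigma\longrightarrow g_*\cO_D\longrightarrow0.
\end{equation}

Since $\cO_W\subset\nu_*\cO_X$, the scheme $W$ is reduced, and it is of finite type by the Artin-Tate lemma. It is proper because $\nu$ is finite and surjective. The sequence \eqref{equation:pinching} remains exact after completion at a point and after extension of the ground field. Over $\C$, the space $W$ is also the pushout in the classical topology, since the natural map from that pushout is a continuous bijection from a compact space to a Hausdorff space.

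\subsection{The surface of a realization}
Let $\cP$ be a triangular presentation with simple link. A \emph{realization} of $\cP$ consists of the following data.
\begin{enumerate}
\item A smooth, connected, simply connected complex projective surface $X$.
\item A simple normal crossing curve $D=\bigcup_{u\in V}D_u$ in $X$, with $D_u\cong\PP^1$, whose dual graph is $\Lambda(\cP)$. We write $p(c)$ for the node corresponding to a corner $c$.
\item For each generator $a$, an isomorphism $\tau_a:D_{a^+}\to D_{a^-}$ such that
\begin{equation}\label{equation:matching}
\tau_a(p(\alpha^+))=p(\alpha^-)\qquad\text{for every side $\alpha$ labelled $a$}.
\end{equation}
\end{enumerate}

Let $C_a$ be a copy of $D_{a^+}$, identified with $D_{a^-}$ by $\tau_a$. By \eqref{equation:matching}, each side labelled $a$ marks one point of $C_a$, and these $n_a$ points are distinct. Form $\Sigma$ from $\bigsqcup_aC_a$ by pinching, for each triangle, the points marked by its three sides to a single point. At this point $\Sigma$ is formally isomorphic to the union of the coordinate axes in $\C^3$. As a proper curve, $\Sigma$ is projective.

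The map $\bigsqcup_uD_u\to\Sigma$ takes the same value at the two preimages of each node of $D$. It therefore descends to a finite surjection $g:D\to\Sigma$. Set $W=X\sqcup_D\Sigma$.

\begin{proposition}\label{proposition:gluing}
The surface $W$ is proper and irreducible, has normal crossings, and has normalization $X$. Its dual complex is $|\cP|$, and $\pi_1(W)\cong\pi_1(|\cP|)$.
\end{proposition}

\begin{proof}
The map $\nu$ is finite, surjective and birational, so $W$ is irreducible with normalization $X$. Normal crossings can be checked on completed local rings, which we compute from \eqref{equation:pinching}. Outside $\Sigma$ the surface is smooth. A smooth point of $\Sigma$ has two preimages, and $g$ is a local isomorphism at both. The completed local ring of $W$ there is
\[
\C[[z_1,z_3]]\times_{\C[[z_3]]}\C[[z_2,z_3]]\cong\C[[z_1,z_2,z_3]]/(z_1z_2).
\]

Now take the point of $\Sigma$ belonging to a triangle. Number its sides $1,2,3$, and let $z_i$ be a parameter on the branch of $\Sigma$ marked by side $i$. The preimages of the point are the three distinct nodes $p_{12},p_{13},p_{23}$ belonging to the corners of the triangle. The two branches of $D$ at $p_{ij}$ map isomorphically onto the branches $i$ and $j$ of $\Sigma$. This remains true when two sides have the same label, because they mark different points of $C_a$. We may thus use $z_i,z_j$ as formal coordinates on $X$ at $p_{ij}$, with $D=\{z_iz_j=0\}$. By \eqref{equation:pinching}, the completed local ring of $W$ consists of the triples $f_{ij}\in\C[[z_i,z_j]]$ which agree on their common axes. This ring is $\C[[z_1,z_2,z_3]]/(z_1z_2z_3)$. Hence $W$ has normal crossings. It has one double curve for each generator and one triple point for each relator, with the incidences of $|\cP|$.

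It remains to compute $\pi_1(W)$. In each sphere $C_a$ choose an embedded star whose centre is unmarked and whose arms end at the marked points. The images of the stars form a graph $\Theta\subset\Sigma$, and $\Lambda=g^{-1}(\Theta)\subset D$ is the barycentric subdivision of $\Lambda(\cP)$. The curves $\Sigma$ and $D$ are obtained from $\Theta$ and $\Lambda$ by attaching one $2$-cell for each irreducible component. The attaching maps factor through the stars, so they are null-homotopic.

Since $(X,D)$ is triangulable, $W$ is homotopy equivalent to the double mapping cylinder
\[
Z=X\cup(D\times[0,1])\cup\Sigma.
\]
Let $Z'=X\cup(\Lambda\times[0,1])\cup\Theta$. We obtain $Z$ from $Z'$ by attaching the $2$-cells of $\Sigma$ along null-homotopic loops and then attaching $3$-cells. Thus $\pi_1(Z)\cong\pi_1(Z')$. Since $X$ is simply connected, van Kampen's theorem gives $\pi_1(Z')\cong\pi_1(Z'/X)$.

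The space $Z'/X$ is the mapping cone of $g:\Lambda\to\Theta$. To identify it, embed $\Theta$ in $|\cP|$ by joining the centre of each triangle to the midpoints of its sides. Cutting $|\cP|$ along $\Theta$ leaves the cone over the subdivided link, and the map which glues it back is $g$. Hence $Z'/X$ is homeomorphic to $|\cP|$.
\end{proof}

\section{Admissible presentations}\label{section:compatible}

We look for realizations in which the curves $D_u$ come from lines in $\PP^2$. The obstacle is \eqref{equation:matching}. Three points on one line can always be sent to three points on another, but each further point imposes a condition on cross-ratios.

\begin{definition}\label{definition:admissible}
A triangular presentation $\cP$ is \emph{admissible} if its link is simple, $m\geq4$, and $n_a\geq3$ for every generator $a$. A generator with $n_a>3$ is \emph{heavy}, and so are the sides labelled by it.

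Fix distinct slopes $s(u)\in\Q$ for $u\in V$. A \emph{height function} is a map $h:V\to\Q$. It determines lines $L_u\subset\PP^2$ with affine equations
\[
y=s(u)x+h(u).
\]
It is \emph{generic} if no three of these lines are concurrent. For a corner $c=\{u,v\}$, the lines $L_u$ and $L_v$ meet at the point with first coordinate
\[
x_c(h)=-\frac{h(u)-h(v)}{s(u)-s(v)}.
\]
The height function is \emph{compatible} if
\begin{equation}\label{equation:compatible}
x_{\alpha^+}(h)=x_{\alpha^-}(h)\qquad\text{for every heavy side }\alpha.
\end{equation}
\end{definition}

Let $\Aff\subset\Q^V$ be the two-dimensional space of functions $\lambda s+\mu$. Adding such a function to $h$ translates the whole arrangement and changes every $x_c$ by $-\lambda$. So both properties depend only on the class of $h$ in $\Q^V/\Aff$. The next lemma is the counterpart of the dimension estimate in \cite[Section 3]{Ge}.

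\begin{lemma}\label{lemma:surplus}
Let $\cP$ be admissible. The compatible classes form a linear subspace of $\Q^V/\Aff$ of dimension at least
\begin{equation}\label{equation:surplus}
2m-2-12\,(\chi(\cP)-1).
\end{equation}
If $h$ is compatible and generic, there are projective isomorphisms $\tau_a:L_{a^+}\to L_{a^-}$, defined over $\Q$, which satisfy \eqref{equation:matching} for the points $p(\{u,v\})=L_u\cap L_v$.
\end{lemma}

\begin{proof}
The equations \eqref{equation:compatible} are linear. Euler's formula gives
\[
\sum_a(n_a-3)=3r-3m=3(\chi(\cP)-1).
\]
All terms on the left are nonnegative, and $n_a\leq4(n_a-3)$ when $a$ is heavy. So there are at most $12(\chi(\cP)-1)$ heavy sides, which proves \eqref{equation:surplus}.

Let $h$ be compatible and generic. Since the link is simple and no three lines are concurrent, the $n_a$ points $p(\alpha^+)$ on $L_{a^+}$ are distinct, as are the points $p(\alpha^-)$ on $L_{a^-}$. If $n_a=3$, let $\tau_a$ be the unique projective map which matches them. If $a$ is heavy, let $\tau_a$ be the map which preserves the coordinate $x$.
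\end{proof}

The bound on the number of equations depends only on the homotopy type of $|\cP|$, while the number of unknowns is $2m$. We can therefore gain unknowns by enlarging $\cP$ within its homotopy type. To reach general position, we arrange that every equation contains unknowns which occur in no other equation.

Let $\cP$ be any triangular presentation. For each side $\alpha$ of $\cP$, with label $a$, introduce six new generators $b_i=b_i^\alpha$ and the six relations in the table below. The corners of their triangles are read off from \eqref{equation:corners}.
\begin{equation}\label{equation:block}
\begin{array}{c|ccc}
\text{relation}&\multicolumn{3}{c}{\text{corners}}\\ \hline
b_2=b_1b_1&\{b_2^+,b_1^+\}&\{b_1^-,b_1^+\}&\{b_1^-,b_2^-\}\\[2pt]
b_3=b_1b_2&\{b_3^+,b_1^+\}&\{b_1^-,b_2^+\}&\{b_2^-,b_3^-\}\\[2pt]
b_3=b_2b_4&\{b_3^+,b_2^+\}&\{b_2^-,b_4^+\}&\{b_4^-,b_3^-\}\\[2pt]
b_3=b_4b_5&\{b_3^+,b_4^+\}&\{b_4^-,b_5^+\}&\{b_5^-,b_3^-\}\\[2pt]
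b_5=b_4b_6&\{b_5^+,b_4^+\}&\{b_4^-,b_6^+\}&\{b_6^-,b_5^-\}\\[2pt]
b_5=b_6\,a&\{b_5^+,b_6^+\}&\{b_6^-,a^+\}&\{a^-,b_5^-\}
\end{array}
\end{equation}
We call these the \emph{block} of $\alpha$. In the original relator, replace the label $a$ of $\alpha$ by $b_6^\alpha$, keeping its exponent. Doing this for all sides of $\cP$ gives the \emph{refinement} $\cP'$.

\begin{proposition}\label{proposition:refinement}
The complexes $|\cP'|$ and $|\cP|$ are homotopy equivalent. In $\cP'$, every new generator occurs exactly three times, and every old generator occurs as often as in $\cP$. The link $\Lambda(\cP')$ is simple.
\end{proposition}

\begin{proof}
Let $Y_\alpha$ be the subcomplex formed by the loops $a,b_1,\ldots,b_6$ and the six triangles of the block of $\alpha$. Reading the table from bottom to top, we can collapse these triangles within $Y_\alpha$ through the successively free edges $a,b_6,b_5,b_4,b_3,b_2$. Thus $Y_\alpha$ is homotopy equivalent to the circle $b_1$, and in $\pi_1(Y_\alpha)=\langle b_1\rangle$ we have
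\[
b_2=b_5=b_1^2,\qquad b_3=b_1^3,\qquad b_4=b_6=a=b_1.
\]
The inclusion of the circle $a$ in $Y_\alpha$ is therefore a homotopy equivalence. So $Y_\alpha$ strongly deformation retracts onto this circle, and the retraction sends $b_6$ to a loop homotopic to $a$. Together these maps deformation retract the union of the old loops and all the $Y_\alpha$ onto the $1$-skeleton of $|\cP|$. They carry the attaching maps of the remaining triangles of $|\cP'|$ to maps homotopic to the original relators. Hence $|\cP'|\simeq|\cP|$.

Each of $b_1,\ldots,b_5$ occurs three times in its block. The generator $b_6$ occurs twice there and once in the modified relator. The occurrence of $a$ which was removed from that relator is replaced by its occurrence in the last row.

The eighteen corners in \eqref{equation:block} are distinct two-element sets. Each contains an end of a new generator of its own block and no end of a new generator of another block. The three corners of a modified relator join ends of new generators from three different pairs of blocks, and these blocks are attached to no other modified relator. So the link has no loops or multiple edges.
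\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2}]
By Proposition \ref{proposition:refinement}, the refinement $\cP'$ is admissible, its complex has the required homotopy type, and its heavy generators are old. Thus every heavy side of $\cP'$ is the side labelled $a$ in the last row of a block, say the block of $\alpha$. By the table, equation \eqref{equation:compatible} for this side holds if and only if there is $t_\alpha\in\Q$ with
\begin{equation}\label{equation:solved}
\begin{aligned}
h(b_6^-)&=h(a^+)+\bigl(s(a^+)-s(b_6^-)\bigr)t_\alpha,\\
h(b_5^-)&=h(a^-)+\bigl(s(a^-)-s(b_5^-)\bigr)t_\alpha.
\end{aligned}
\end{equation}
Call $b_5^-,b_6^-$ the \emph{tied pair} of this block. Different blocks have disjoint tied pairs, and no end of an old generator is tied. Hence the numbers $t_\alpha$ and the heights of the untied ends are linear coordinates on the space $\mathcal H$ of compatible height functions.

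Three distinct lines $L_u,L_v,L_w$ are concurrent exactly when
\begin{equation}\label{equation:concurrent}
(s(v)-s(w))h(u)+(s(w)-s(u))h(v)+(s(u)-s(v))h(w)=0.
\end{equation}
All three coefficients are nonzero. We claim that the left side does not vanish identically on $\mathcal H$. This is clear if none of $u,v,w$ is tied. If $\{u,v,w\}$ contains exactly one member of some tied pair, the corresponding $t_\alpha$ has a nonzero coefficient. In the remaining case the triple consists of one tied pair and one untied end, say $w$. At least one of the ends $a^+,a^-$ in \eqref{equation:solved} differs from $w$, and its height has a nonzero coefficient. This proves the claim.

The non-generic elements of $\mathcal H$ therefore lie in finitely many proper subspaces. These cannot cover a vector space over $\Q$.
\end{proof}

\begin{example}\label{example:seven}
Some presentations need no refinement. Take generators $a_i$ and relators $a_ia_{i+1}a_{i+3}$ for $i\in\Z/7$. In the link, $a_i^-$ is joined to $a_{i+1}^+$, $a_{i+2}^+$ and $a_{i+4}^+$, so the link is simple. Every generator occurs three times and $\chi(\cP)=1$. There are no heavy sides, and every height function is compatible. The function $h=s^2$ is generic, since its fourteen lines are tangent to a smooth conic.
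\end{example}

\section[Proof of Theorem 1.1]{Proof of Theorem \ref{main}}\label{section:proof-main}
Let $G$ be a finitely presented group. By Lemma \ref{lemma:presentations} and Theorem \ref{main-2}, it has an admissible presentation $\cP$ with a generic compatible height function. Let $L_u$ be the resulting $2m$ lines, and let $\tau_a$ be the pairings of Lemma \ref{lemma:surplus}.

Let $X\to\PP^2$ be the blow-up of those points $L_u\cap L_v$, $u\neq v$, for which $\{u,v\}$ is not an edge of $\Lambda(\cP)$. Let $D_u$ be the strict transform of $L_u$, and put $D=\bigcup_uD_u$. The surface $X$ is simply connected. Since no three lines are concurrent, $D$ is a simple normal crossing curve with dual graph $\Lambda(\cP)$. Each $D_u$ maps isomorphically onto $L_u$, so the maps $\tau_a$ complete these data to a realization of $\cP$.

Proposition \ref{proposition:gluing} gives a proper irreducible normal crossing surface $W$ with normalization $\nu:X\to W$ and $\pi_1(W)\cong G$. All lines, points and pairings are defined over $\Q$, and pinching commutes with field extension. So $W$ is defined over $\Q$.

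It remains to prove that the canonical bundle is ample, which also shows that $W$ is projective. As $W$ has hypersurface singularities, its dualizing sheaf $\omega_W$ is invertible, and
\[
\nu^*\omega_W\cong\cO_X(K_X+D);
\]
see \cite[Section 5.1]{KollarBook}. A line bundle on a proper scheme is ample if its pullback by a finite surjective map is ample \cite[Exercise III.5.7]{Hartshorne}. It therefore suffices to show that $A=K_X+D$ is ample.

Let $H$ be the pullback of the class of a line and let $E$ be the sum of the exceptional curves. Each blown-up point lies on exactly two of the lines. Hence $K_X\sim-3H+E$ and $D\sim2mH-2E$, and
\begin{equation}\label{equation:canonical}
A\sim(2m-3)H-E,\qquad 2A\sim D+(2m-6)H.
\end{equation}
The first formula shows that $A$ has degree $1$ on every exceptional curve. By adjunction,
\[
A\cdot D_{a^\pm}=-2+n_a>0.
\]
Any other irreducible curve $C$ satisfies $D\cdot C\geq0$ and $H\cdot C>0$. Since $m\geq4$, the second formula in \eqref{equation:canonical} gives $A\cdot C>0$. Finally,
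\[
2A^2=A\cdot D+(2m-6)(2m-3)>0.
\]
By the Nakai-Moishezon criterion \cite[Theorem V.1.10]{Hartshorne}, $A$ is ample. \qed

\section{Homotopy types and Dirichlet tilings}\label{section:further}

\subsection[Proof of Theorem 1.3]{Proof of Theorem \ref{main:homotopy}}
The condition $n_a\geq3$ forces $\chi(\cP)\geq1$. To reach all homotopy types, we construct a larger arrangement and glue only some of its lines.

By Lemma \ref{lemma:presentations}, we may assume that the given complex is $|\cP_0|$ for a triangular presentation $\cP_0$. Form $\cP_1$ by adding the relator $aaa$ for every generator $a$. Apply the proof of Theorem \ref{main-2} and the construction of Section \ref{section:proof-main} to the refinement $\cP_1'$. This gives a realization $(X,D,\tau)$ of $\cP_1'$ and a projective surface $W_1=X\sqcup_D\Sigma$.

The generators and relators of $\cP_0'$ are among those of $\cP_1'$. Any other relator of $\cP_1'$ has at most one side labelled by a generator of $\cP_0'$, namely the side labelled $a$ in the last row of \eqref{equation:block}. So none of its corners joins two ends of generators of $\cP_0'$. It follows that the union $D_0$ of the curves $D_u$ belonging to $\cP_0'$ has dual graph $\Lambda(\cP_0')$. With the same maps $\tau_a$, it is a realization of $\cP_0'$.

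Let $W_0=X\sqcup_{D_0}\Sigma_0$ be the corresponding surface. By Propositions \ref{proposition:gluing} and \ref{proposition:refinement}, it is a proper irreducible normal crossing surface with normalization $X$ and dual complex $|\cP_0'|\simeq|\cP_0|$. The natural map $\Sigma_0\to\Sigma$ and the universal property of the pushout factor $X\to W_1$ through $W_0$. The resulting map $W_0\to W_1$ is proper with finite fibres, and hence finite. Therefore $W_0$ is projective. \qed

\subsection[Proof of Theorem 1.4]{Proof of Theorem \ref{main:dirichlet}}
The Dirichlet tiling of $\Gamma$ based at $x$ is the Voronoi tiling of the orbit $\Gamma x$. We will find six elements of $\Gamma$ whose tiles share a face of codimension four for all $x$ in an open set. The following theorem allows us to remove the other elements which would interfere.

\begin{theorem}[Bergeron-Haglund-Wise \cite{BHW}]\label{theorem:BHW}
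In a cocompact arithmetic lattice of simplest type in $SO_0(n,1)$, every geometrically finite subgroup is an intersection of subgroups of finite index.
\end{theorem}

\noindent\emph{Step 1: the lattice.}
Use the hyperboloid model of $\HH^n$ for the quadratic form
\[
q(z)=-\sqrt2\,z_0^2+(z_1^2+z_1z_2+z_2^2)+(z_3^2+z_3z_4+z_4^2)+\sum_{i=5}^nz_i^2.
\]
Its Galois conjugate is positive definite, so $\Delta=SO_0(q)\cap GL_{n+1}(\Z[\sqrt2])$ is a cocompact arithmetic lattice of simplest type. By Selberg's lemma, $\Delta$ has a torsion-free normal subgroup $\Gamma_1$ of finite index.

Put $\zeta=e^{i\pi/3}$. Let $\rho\in\Delta$ multiply $z_1+\zeta z_2$ and $z_3+\zeta z_4$ by $\zeta$ and fix the other coordinates. Its eigenvalues on $\C^{n+1}$ are $1,\zeta,\zeta^{-1}$. Let $P_0,P_+,P_-$ be the corresponding spectral projections. The images $E_\pm$ of $P_\pm$ have dimension two. The elements $\rho,\ldots,\rho^5$ have the same fixed points in $\HH^n\cup\partial\HH^n$.

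Fix bases of $E_\pm$ and consider the polynomial
\[
\delta(g)=\det\bigl(P_+g:E_-\longrightarrow E_+\bigr).
\]
Complex conjugation of $z_1+\zeta z_2$ and $z_3+\zeta z_4$ defines an element of $SO_0(q)$ which exchanges $E_+$ and $E_-$. So $\delta$ does not vanish identically on $SO_0(q)$, and the Borel density theorem gives $g\in\Gamma_1$ with $\delta(g)\neq0$. In particular $g$ does not commute with $\rho$. As a nontrivial element of $\Gamma_1$, it is loxodromic.

Neither endpoint of the axis of $g$ is fixed by $\rho$. Otherwise, by discreteness, $g$ and $\rho g\rho^{-1}$ would have the same axis and would translate it in the same way. They would then be equal, because $\Gamma_1$ is torsion-free. Moreover, $\delta(g^N)$ is a matrix coefficient of the $N$-th power of the invertible matrix $\bigwedge^2g$. It satisfies a linear recurrence which can be run backwards, so it is nonzero for infinitely many $N>0$.

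\medskip
\noindent\emph{Step 2: the group $\Gamma$.}
Choose $y_0\in\HH^n$ fixed by $\rho$. For large $N$ with $\delta(g^N)\neq0$, set
\[
x_0=g^Ny_0,\qquad R=d(x_0,y_0),\qquad\sigma=g^N\rho^{-1}g^{-N},\qquad
\gamma_j=\rho^j\sigma^j\quad(j\in\Z/6).
\]
Then $\sigma$ fixes $x_0$, so $\gamma_jx_0=\rho^jx_0$. Also $\gamma_j=(\rho^jg^N\rho^{-j})g^{-N}$ lies in $\Gamma_1$.

Each endpoint of the axis of $g$ has six distinct images under the powers of $\rho$. Hence there is $\theta>0$ such that, for all large $N$, the six segments $\rho^j[y_0,x_0]$ make pairwise angles at least $\theta$ at $y_0$, and the six segments $\sigma^j[x_0,y_0]$ do the same at $x_0$. We recall a standard fact about broken geodesics. There is $C=C(\theta)$ such that, for large $R$, a path of $k$ segments of length $R$ meeting at angles at least $\theta$ has endpoints at distance at least $k(R-C)$.

Map the Bass-Serre tree of $\Z/6*\Z/6$ equivariantly to $\HH^n$, sending the generators to $\rho,\sigma$ and the base edge to $[y_0,x_0]$. For large $N$, the fact above shows that this is a quasi-isometric embedding. So $G_0=\langle\rho,\sigma\rangle$ is convex cocompact. It also shows that every point of $G_0x_0$ other than the six points $\rho^jx_0$ is at distance at least $3(R-C)>R+1$ from $y_0$. Fix such an $N$.

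The group $G_0\cap\Gamma_1$ has finite index in $G_0$, so it is convex cocompact. It contains the $\gamma_j$. Since $\Gamma_1$ acts freely, it is disjoint from the finite set
\[
\{\gamma\in\Gamma_1:d(y_0,\gamma x_0)\leq R+1\}\setminus\{\gamma_0,\ldots,\gamma_5\}.
\]
By Theorem \ref{theorem:BHW}, some subgroup $\Gamma$ of finite index in $\Gamma_1$ contains the $\gamma_j$ and is also disjoint from this set. The manifold $\HH^n/\Gamma$ is closed and orientable. If $d(x,x_0)<1/4$ and $d(y,y_0)<1/4$, then
\begin{equation}\label{equation:nearest}
d(y,\gamma_jx)<R+\tfrac12<d(y,\gamma x)
\qquad\text{for all $j$ and all }\gamma\in\Gamma\setminus\{\gamma_0,\ldots,\gamma_5\}.
\end{equation}

\medskip
\noindent\emph{Step 3: the open set.}
Let $Q_0,Q_+,Q_-$ be the spectral projections of $\sigma$ for $1,\zeta,\zeta^{-1}$. Expanding $\rho^j\sigma^j$ gives
\[
\gamma_j=\sum_{k=-2}^{2}\zeta^{jk}T_k,\qquad
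T_1=P_+Q_0+P_0Q_+,\quad T_2=P_+Q_+,\quad T_{-k}=\overline{T_k}.
\]
The frequency $k=3$ is absent. For a real vector $x$, let $S(x)$ be the span of the differences $\gamma_jx-\gamma_0x$. By Fourier inversion on $\Z/6$, it equals the span of the real and imaginary parts of $T_1x$ and $T_2x$. Thus $\dim S(x)\leq4$ for every $x$. For $x\in\HH^n$, the points equidistant from all six $\gamma_jx$ are those of $\HH^n\cap S(x)^\perp$.

We have $P_+x_0\neq0$, since $\rho$ moves $x_0$. The image of $Q_+$ is $g^NE_-$, and $P_+$ maps it onto $E_+$ because $\delta(g^N)\neq0$. Choose $w\in g^NE_-$ such that $P_+x_0$ and $P_+w$ form a basis of $E_+$, and put $x_\varepsilon=x_0+\varepsilon(w+\bar w)$. Then
\[
T_1x_\varepsilon=P_+x_0+\varepsilon P_0w,\qquad T_2x_\varepsilon=\varepsilon P_+w.
\]
So $S(x_\varepsilon)$ has dimension four for small $\varepsilon>0$. As $\varepsilon\to0$, it converges to the real part of $E_+\oplus E_-$, which is orthogonal to $y_0$.

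Fix $\varepsilon$ so small that the point $x_1\in\HH^n$ proportional to $x_\varepsilon$ satisfies $d(x_1,x_0)<1/4$, and that $S(x_1)^\perp$ contains a point of $\HH^n$ at distance less than $1/4$ from $y_0$. Since four is the largest possible dimension, $S(x)$ has dimension four and varies continuously for $x$ near $x_1$. Both properties therefore persist for all $x$ in an open neighbourhood $U$ of $x_1$.

Let $x\in U$, and take $y\in\HH^n\cap S(x)^\perp$ with $d(y,y_0)<1/4$. By \eqref{equation:nearest}, the tiles containing $y$ are exactly those of the six distinct points $\gamma_jx$. Near $y$ their intersection is $\HH^n\cap S(x)^\perp$, which has codimension four. The tiling is not simple. \qed

\section{Consequences}\label{section:consequences}

\subsection{Varieties of other dimensions}

\begin{corollary}
Let $n\geq1$. Every finitely presented group is the fundamental group of an irreducible projective normal crossing variety of dimension $n$ if and only if $n\geq2$.
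\end{corollary}

\begin{proof}
For $n\geq2$, take $W\times\PP^{n-2}$. The fundamental group of an irreducible nodal curve is the free product of a closed orientable surface group and a free group, so it is torsion-free.
\end{proof}

\subsection{Stable surfaces}
A projective normal crossing surface with ample canonical bundle is a Gorenstein stable surface. Theorem \ref{main} shows that irreducibility places no restriction on the fundamental group of such a surface. Each group occurs infinitely often.

\begin{corollary}
For every finitely presented group $G$ there is an integer $\chi$ with the following property. There are irreducible stable surfaces $W$ with normal crossings such that $\pi_1(W)\cong G$, $\chi(\cO_W)=\chi$, and $K_W^2$ is arbitrarily large.
\end{corollary}

\begin{proof}
Let $W$ be constructed from $\cP$ as in Section \ref{section:proof-main}. We have $\chi(\cO_\Sigma)=m-2r$ and $\chi(\cO_D)=2m-3r$. By \eqref{equation:pinching},
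\[
\chi(\cO_W)=1+(m-2r)-(2m-3r)=\chi(\cP).
\]
The number of blown-up points is $\binom{2m}{2}-3r$, so \eqref{equation:canonical} gives
\[
K_W^2=(2m-3)^2-\binom{2m}{2}+3r=2m^2-8m+6+3\chi(\cP).
\]
Repeated refinement preserves $\chi(\cP)$ and makes $m$ arbitrarily large.
\end{proof}

For instance, the surface obtained from Example \ref{example:seven} has $\chi(\cO_W)=1$ and $K_W^2=51$.

\subsection{Undecidability}

\begin{corollary}
No algorithm decides whether an irreducible normal crossing surface, given as in Section \ref{section:proof-main} by rational lines, points and pairings, is simply connected.
\end{corollary}

\begin{proof}
These data can be computed from a finite presentation of $G$. Indeed, the refinement is explicit, and a generic element of $\mathcal H$ is found by enumeration. Such an algorithm would thus decide whether a finitely presented group is trivial, which is impossible by the Adian-Rabin theorem \cite{Rabin}.
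\end{proof}

\end{document}
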